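\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\noi}{\noindent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\kk}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\jb}[1]{\langle #1 \rangle}
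\newcommand{\nn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title[Optimal nonlinear smoothing under randomization]
{Optimal nonlinear smoothing under randomization for the periodic KdV and its non-integrable variants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periodic KdV equation and its dispersive perturbations of order at most two, such as the Benjamin and Ostrovsky equations, with Gaussian initial data of regularity $\al-\frac12-$, $\al\le0$. Without complete integrability, we prove almost sure local well-posedness for $\al>-\frac9{16}$, that is, down to $H^{-\frac{17}{16}+}(\T)$. We also find the exact regularity of the nonlinear part: it gains $1+2\al$ derivatives if $\al>-\frac12$, and none otherwise. For $\al>-\frac12$, an explicit random phase correction raises the gain to exactly one derivative. For KdV itself, these gains persist for all times.
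\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear smoothing for KdV with random initial data}

Let $\{g_n\}_{n\ge1}$ be independent standard complex Gaussians on $(\Omega,\mathcal F,P)$, and put $g_{-n}=\overline{g_n}$. The series
\begin{equation}\label{IV}
u_0(x)=\sum_{n\ne0}\frac{g_n}{|n|^\al}e^{inx},\qquad x\in\T=\R/2\pi\Z,
\end{equation}
belongs almost surely to $H^s(\T)$ exactly when $s<\al-\frac12$. The case $\al=0$ is white noise.

Following Bourgain \cite{B96}, one solves a dispersive equation with such data by showing that the nonlinear part of the solution is smoother than the linear part. T.~Oh \cite[Theorem 1.1]{Oh} did this for the Korteweg-de Vries equation (KdV). For $\al\in(\al_0,0]$, $\al_0\approx-0.0316$, he constructed local solutions in
\begin{equation}\label{class}
e^{-t\dx^3}u_0+C([-T,T];H^{-\frac12+}(\T)).
\end{equation}
He avoided complete integrability, with non-integrable variants of KdV in mind, and noted that $\al_0$ is not sharp. We ask for which $\al$ there is nonlinear smoothing, how large it is, and whether the answer depends on integrability.

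We recall the related results. KdV is well-posed in $H^s(\T)$, $s\ge-\frac12$, by contraction \cite{B93,KPV,CKSTT}. With integrability, it is globally well-posed in $H^{-1}(\T)$ \cite{KT,KV}, and this is sharp \cite{Mo}. Hence solutions exist for \eqref{IV} when $\al>-\frac12$, and their Fourier coefficients obey the bounds of Kappeler-Molnar \cite{KM}. Without integrability, McConnell and S.~Oh \cite{MO} reached $s>-\frac23$ for small data. Darwich \cite{Da} treated the Ostrovsky equation with white noise data.

Deterministic nonlinear smoothing was proved for $s>-\frac12$ by Erdo\u{g}an-Tzirakis \cite{ET}; see also \cite{KST}. In the same range, S.~Oh \cite{SO} gained almost one derivative after a resonant phase shift. These smoothing theorems do not apply to \eqref{IV} with $\al\le0$.

\subsection{KdV and its non-integrable variants}

Let $\ell:\Z\to\R$ be odd, with bounded second differences:
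\begin{equation}\label{ell}
\sup_n|\ell(n+1)-2\ell(n)+\ell(n-1)|<\infty.
\end{equation}
With $\mathcal L$ the Fourier multiplier with symbol $i\ell(n)$, we consider
\begin{equation}\label{KDV}
u_t+u_{xxx}+uu_x=\mathcal Lu,\qquad u|_{t=0}=u_0.
\end{equation}
This is KdV if $\ell=0$, the Benjamin equation if $\ell(n)=cn|n|$, and the Ostrovsky equation if $\ell(n)=c/n$ for $n\ne0$. Put
\[\ld(n)=n^3+\ell(n),\qquad
\Phi(n_1,\dots,n_d)=\sum_j\ld(n_j)-\ld\Big(\sum_jn_j\Big),\]
and let $S(t)$ be the linear flow, with symbol $e^{it\ld(n)}$. We also use the corrected flow
\[\Psi(x,t)=\sum_{n\ne0}e^{it(\ld(n)+\theta_n)}\,\widehat u_0(n)e^{inx},\]
where, for large $|n|$,
\begin{equation}\label{theta}
\theta_n=\frac{n^2|\widehat u_0(n)|^2}{\Phi(n,n)}
+\sum_{m\ge1,\,m\ne|n|}\Big(\frac{n(n+m)}{\Phi(n,m)}+\frac{n(n-m)}{\Phi(n,-m)}\Big)|\widehat u_0(m)|^2.
\end{equation}
The finitely many other $\theta_n$ play no role and may be set to $0$. For KdV, $\theta_n=-|\widehat u_0(n)|^2/(6n)$. Finally, let $u^J$ be the global smooth solution of \eqref{KDV} whose initial data is \eqref{IV} truncated to $|n|\le J$.

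\begin{theorem}\label{THM:1}
Assume \eqref{ell} and let $\al\in(-\frac9{16},0]$. There are $c,\dl>0$ and, for all small $T>0$, events $\Omega_T$ with $P(\Omega_T^c)<e^{-c/T^\dl}$ on which the following hold.
\begin{enumerate}
\item[(i)] The solutions $u^J$ converge to a limit $u$ in $C([-T,T];H^s)$ for every $s<\al-\frac12$.
\item[(ii)] We have $u-S(t)u_0\in C([-T,T];H^\s)$ if and only if
\[\s<\al-\tfrac12+\max(1+2\al,0).\]
\item[(iii)] We have $u-\Psi\in C([-T,T];H^\s)$ for
\[\s<\al-\tfrac12+\min(1,8\al+5).\]
When $\al>-\frac12$, this condition is also necessary.
\end{enumerate}
\end{theorem}

Thus $\al=-\frac12$ is the threshold for nonlinear smoothing. The solutions continue to exist past it, outside $H^{-1}(\T)$, but their nonlinear part is then as rough as the data. The decomposition \eqref{class} holds exactly for $\al>-\frac13$. For white noise, the nonlinear part lies in $H^{\frac12-}$ and not in $C([-T,T];H^{\frac12})$.

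The next theorem is the only place where we use results that rest on complete integrability.

\begin{theorem}\label{THM:2}
Let $\ell=0$ and $\al\in(-\frac12,0]$, and let $u\in C(\R;H^{-1})$ be the solution given by \cite{KT}. Then, almost surely, \textup{(ii)} and \textup{(iii)} hold for every $T>0$.
\end{theorem}

\begin{remark}\rm
As in \cite{KT,KV}, a solution is a limit of smooth solutions. We identify this limit as the unique solution, in a ball, of a transformed system (Subsection \ref{SUBSEC:LWP}). For KdV it agrees with the solutions of \cite{Oh} and \cite{KT} whenever those are defined.
\end{remark}

\begin{remark}\rm
We do not claim that $-\frac9{16}$ is optimal in (i). The Fourier coefficients of the second Picard iterate have finite variance for $\al>-\frac34$, and our argument does not reach that value. We also do not obtain global solutions when $\ell\ne0$.
\end{remark}

\begin{remark}\rm
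The proof borrows several ideas. The Miura map \cite{Mi} was generalized, in a different way, in \cite{CCT}. Normal forms for periodic KdV appear in \cite{BIT,ET,SO}. Phases depending on the data go back to \cite{TT,NTT}, and Oh-Tzvetkov-Wang \cite{OTW} expanded around a random resonant flow. The forms $Z_3,Z_5$ in Subsection \ref{SUBSEC:NF} are modelled on the Lyapunov-Schmidt expansion for the Dirac operator \cite{DM}. We need one polynomial identity for them, which we verify directly.
\end{remark}

Sections \ref{SEC:2} and \ref{SEC:3} contain notation and basic estimates. Section \ref{SEC:4} constructs the solutions. Section \ref{SEC:5} proves the optimality statements and Theorem \ref{THM:2}.

\section{Notation}\label{SEC:2}

Functions on $\T$ are real-valued, $f_n$ denotes a Fourier coefficient, and $\int$ is the mean over $\T$. We write $\PP f=f-\int f$, and $\PP_K$ for the projection onto $|n|\le K$. Let $\Lambda$ be the multiplier with symbol $i\ld(n)$. We set
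\[N=|n|,\qquad \jb n=\max(1,|n|),\qquad |f|_s=\sup_n\jb n^s|f_n|.\]
An exponent $a+$ means $a+\eps$ for every $\eps>0$, with a constant depending on $\eps$.

A tuple of integers is \emph{paired} if two of its entries add up to zero. For a triple, put $\Delta=(a+b)(b+c)(c+a)$. The symbol $\sum^*$ denotes a sum over unpaired triples, that is, over $\Delta\ne0$. We put $\iota(y)=1/y$ for $y\ne0$, and $\iota(0)=0$.

A \emph{polynomial} is a finite sum of forms
\[X(w)=\sum s(n_1,\dots,n_d)\,w_{n_1}\cdots w_{n_d},\qquad d\ge1,\]
in a smooth mean-zero function $w$, where the symbol $s$ grows at most polynomially. It has \emph{frequency} $n$ if only tuples with sum $n$ occur. All degrees below are at most $15$. Let $\D X$ be the polynomial with symbol $i\Phi s$, and let $X'[V]$ be the derivative of $X$ in the direction $\PP V$. If $w_t=\Lambda w+V$ and $X$ has frequency $n$, then
\begin{equation}\label{chain}
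(\dt-i\ld(n))X(w)=\D X+X'[V].
\end{equation}
We measure polynomials by
\[\nn X_\be=\sup\Big\|X\Big(\sum_{n\ne0}\varsigma_ng_ne^{inx}\Big)\Big\|_{L^2(\Omega)},\]
the supremum being over finitely supported, real, even sequences with $|\varsigma_n|\le|n|^{-\be}$.

A large parameter $\kk$ is introduced below. Constants in $\lesssim$ may depend on $\ell$ and on the exponents, and polynomially on $\kk$. Constants written $C$ are independent of $\kk$.

\section{Basic lemmata}\label{SEC:3}

Summing \eqref{ell} twice gives
\begin{equation}\label{ell2}
|\ell(x+y+y')-\ell(x+y)-\ell(x+y')+\ell(x)|\le C|yy'|.
\end{equation}
Let $M=\max(|a|,|b|,|c|,|a+b+c|)$. The largest factor of $\Delta$ has size $M$. Applying \eqref{ell2} with the other two, we get
\begin{equation}\label{phase}
\Phi(a,b,c)=-3\Delta\,(1+O(M^{-1})).
\end{equation}
The case $c=0$ covers $\Phi(a,b)$. Fix $\kk$ so large that the last factor in \eqref{phase} lies in $[\frac12,2]$ for $M>\kk$. For $ab(a+b)\ne0$, define
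\[\fb(a,b)=-\frac{3ab(a+b)}{\Phi(a,b)}\quad\text{if }\max(|a|,|b|,|a+b|)>\kk,\]
and $\fb(a,b)=0$ otherwise, and put $\fe=\fb-1$. If $ab(a+b)=0$, put $\fb=\fe=0$. Both symbols are symmetric functions of $(a,b,-a-b)$, and $|\fb|\le2$.

\begin{lemma}\label{LEM:b}
We have $|\fe(a,b)|\lesssim(|a|+|b|)^{-1}$. For $|m|\ge2|n|>0$, we have $|\fe(n,m)-\fe(n,-m)|\lesssim|n|/m^2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{phase}. For the second, we may assume $|m|>\kk$. Then
\[\frac1{\fb(n,m)}-1=\frac{\ell(m+n)-\ell(m)-\ell(n)}{3nm(m+n)},\quad
\frac1{\fb(n,-m)}-1=\frac{\ell(m)-\ell(m-n)-\ell(n)}{3nm(m-n)}.\]
By \eqref{ell2}, the numerators are $O(|nm|)$ and differ by $O(n^2)$.
\end{proof}

\begin{lemma}
For smooth mean-zero data, \eqref{KDV} has a unique global smooth solution.
\end{lemma}

\begin{proof}
Since $\Lambda$ is skew-adjoint, the classical energy method gives local solutions, so it suffices to bound each $H^k$ norm. The $L^2$ norm and $\frac12\sum n^{-1}\ld(n)|u_n|^2-\frac16\int u^3$ are conserved. They control $\|u\|_{H^1}$, because $\ell(n)=O(n^2)$.

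The derivative of $\|\dx^ku\|_{L^2}^2$ is a cubic form on $a+b+c=0$ with symbol $O(|abc|M^{2k-2})$. By \eqref{phase}, its part with $M>\kk$ is cancelled by a cubic correction with symbol $O(M^{2k-2})$. The correction is $O(\|u\|_{H^1}\|u\|_{H^{k-1}}^2)$. The new quartic term is $O(\|u\|_{H^1}^2\|u\|_{H^k}^2)$. Induction on $k$ and Gronwall's inequality finish the proof.
\end{proof}

\begin{lemma}\label{LEM:norm}
We have $\nn{XY}_\be\le C\nn X_\be\nn Y_\be$. For $\be'<\be$,
\begin{equation}\label{tail}
\nn{X-X\circ\PP_K}_\be\le CK^{\be'-\be}\nn X_{\be'}.
\end{equation}
If $X$ has frequency $n$, then $\nn X_\be\le C\jb n^{\be'-\be}\nn X_{\be'}$.
\end{lemma}

\begin{proof}
The first claim follows from H\"older's inequality and Gaussian hypercontractivity, $\|X\|_{L^p}\le p^{d/2}\|X\|_{L^2}$. Let $\psi$ be admissible for $\nn\cdot_\be$ and $K\ge1$. The $L^2(\Omega)$-valued polynomial $t\mapsto X(\PP_K\psi+t(1-\PP_K)\psi)$ is bounded by $\nn X_{\be'}$ on $|t|\le K^{\be-\be'}$. Markov's inequality for polynomials bounds its derivative and gives \eqref{tail}. For the last claim, note that $X\circ\PP_K=0$ if $K<N/15$.
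\end{proof}

From here to the end of Subsection \ref{SUBSEC:NF}, we assume $\frac25<\be<\frac12$ and omit $\be$ from $\nn\cdot_\be$.

\begin{lemma}\label{LEM:wick}
Let $X$ be a form of degree $d\in\{2,3,4\}$ and frequency $k$, with a symmetric symbol $|s|\le1$.
\begin{enumerate}
\item[(a)] The unpaired part of $X$ has norm at most $C\jb k^{\frac{d-1}2-d\be}$.
\item[(b)] If $d=3$ and $|s(k,m,-m)|\le A/|m|$ for all $m\neq0$, where $A\ge\jb k$, then $\nn X\le CA^{1-2\be}\jb k^{-\be}$.
\item[(c)] If $d=4$, $k\ne0$ and $|s(a,b,m,-m)|\le(|a|+|b|)/|m|$, then $\nn X\le C|k|^{\frac32-4\be}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Distinct unpaired monomials are orthogonal. The $d$-fold convolution of $\jb\cdot^{-2\be}$ is $O(\jb k^{d-1-2d\be})$, which gives (a). For the paired parts, use the triangle inequality in $m$. In (b) this gives $\jb k^{-\be}\sum_{m\ge1}\min(1,A/m)m^{-2\be}$. In (c), orthogonality in $(a,b)$ gives $\sum_{m\ge1}m^{-2\be}(m+|k|)^{\frac12-2\be}$.
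\end{proof}

Fix $n\ne0$. For $d=3,5$, we parametrize the tuples with sum $n$ by
\begin{equation}\label{param}
n_j=(-1)^{j-1}(n+y_{j-1}+y_j),\qquad y_0=y_d=0.
\end{equation}
Let $[k]$ be the least element of $\{N,2N,4N,\dots\}$ that is at least $|k|$. The two largest of the $[n_j]$ are always comparable.

\begin{lemma}\label{LEM:sum}
We have
\begin{equation}\label{sum1}
\sum_{[n_1]=M_1,\dots,[n_d]=M_d}\ \prod_{j=1}^{d-1}|\iota(y_j)|\prod_{j=1}^d\jb{n_j}^{-\be}\lesssim\prod_{j=1}^dM_j^{-\be+},
\end{equation}
\begin{equation}\label{sum2}
\sums_{\substack{a+b+c=n\\ \max([a],[b],[c])=M}}\frac{(\jb a\jb b\jb c)^{-\be}}{|\Delta|}\lesssim M^{-1-2\be+}N^{-\be}.
\end{equation}
\end{lemma}

\begin{proof}
Give $\Z$ the measure $\nu=|\iota|$, and put $K_M(y,y')=\jb k^{-\be}\mathbf 1_{[k]=M}$ with $k=n+y+y'$. Both $\nu$ and $\nu*\nu$ are $O(\jb\cdot^{-1+})$. Hence
\[\|K_M(0,\cdot)\|^2_{L^2(\nu)}+\|K_M\|^2_{L^2(\nu\otimes\nu)}\lesssim\sum_{[k]=M}\jb{k-n}^{-1+}\jb k^{-2\be}\lesssim M^{-2\be+}.\]
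Repeated use of the Cauchy-Schwarz inequality gives \eqref{sum1}. In \eqref{sum2} we may assume $|a+c|\sim M$. Then $|\Delta|\sim M|y_1y_2|$, and \eqref{sum1} applies.
\end{proof}

\section{On the construction of solutions}\label{SEC:4}

\subsection{Overview; a modified Miura transform}

Put $u=-6q$, so that $q_t=\Lambda q+3\dx(q^2)$. We make two changes of variables. The first removes the quadratic term. The second leaves only a rotation of each Fourier mode and a remainder in the Cameron-Martin space of the data. Perturbations in that space will be controlled by the norms $\nn\cdot$ alone.

Let $\mathcal B$ and $\mathcal E$ be the bilinear multipliers with symbols $\fb$ and $\fe$. We look for $q$ in the form
\begin{equation}\label{miura}
q=w_x+W,\qquad W=\mathcal B(w,w)=\PP(w^2)+E,\qquad E=\mathcal E(w,w).
\end{equation}
Put $Q=\dx^{-1}W$ and $F=6w_xW$. By the symmetry of $\fb$, $F$ has mean zero. The symmetric symbol of $F_k$ is $2i\fs$, where
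\[\fs(a,b,c)=a\fb(b,c)+b\fb(c,a)+c\fb(a,b).\]
The paired part of $F_n$ is $i\Theta_n(w)w_n$, where $\Theta_n(w)=\sum_{m\ge1}c(n,m)|w_m|^2$ and
\[c(n,N)=-6n\fb(n,n),\qquad c(n,m)=-12m\big(\fb(n,m)-\fb(n,-m)\big)\quad(m\ne N).\]
These coefficients are real and odd in $n$. By Lemma \ref{LEM:b},
\begin{equation}\label{c}
|c(n,m)|\lesssim\frac{\min(m,N)}{\max(m,N)}\ \ (m\ne N),\qquad
\sum_{m\ge1}\frac{|c(n,m)|}{m^r}\lesssim N^{1-r}\ \ (0<r<2).
\end{equation}
The same lemma gives $|\fs(a,b,c)|\lesssim|k|$ for $a+b+c=k\ne0$. Indeed, on unpaired triples $\fs-k$ is a sum of three terms like $a\fe(b,c)$, and $|a|\le|k|+|b|+|c|$. So Lemma \ref{LEM:wick} yields
\begin{equation}\label{QF}
\nn{Q_n}\le CN^{-\frac12-2\be},\qquad\nn{F_n}\lesssim N^{2-3\be}.
\end{equation}

\begin{lemma}\label{LEM:G}
There are polynomials $\NN_n$ of frequency $n$, with $\nn{\NN_n}\lesssim N^{\frac12-4\be}$, having the following property. If $w$ is smooth and \eqref{miura} solves $q_t=\Lambda q+3\dx(q^2)$, then
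\begin{equation}\label{weq}
w_t=\Lambda w+F+G,\qquad G+Q'[G]=\NN(w).
\end{equation}
\end{lemma}

\begin{proof}
Let $V=w_t-\Lambda w$. Then $q_t-\Lambda q=V_x+2\mathcal B(w,V)+\D W$. By the definition of $\fb$, we have $3\dx(w_x^2)-\D W=\dx\NN^{(2)}$, where the quadratic form $\NN^{(2)}$ involves only frequencies up to $\kk$. Substitute $V=F+G$ and use $W_x=2ww_x+E_x$. This gives \eqref{weq} with
\begin{align*}
\dx\NN&=\dx\NN^{(2)}+6WW_x-2\mathcal B(w,F)\\
&=\dx\NN^{(2)}+6\PP(WE_x)-2\mathcal E(w,F).
\end{align*}
Both quartic terms have bounded symbols. It remains to check the hypothesis of Lemma \ref{LEM:wick}\,(c) at $(a,b,m,-m)$, where $a+b=n$ and $|m|\gg A:=|a|+|b|$.

In $WE_x$, the indices $m$ and $-m$ must lie in different factors. A typical symbol is
\[\fb(-m,a)(m+b)\fe(m,b)=m\fe(m,b)+O(A/|m|).\]
In $\mathcal E(w,F)$, the terms with both indices in $F$ are $O(A/|m|)$ by \eqref{c}. The other terms have the symbol
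\[\fe(m,n-m)\fs(-m,a,b)=-m\fe(m,-n)\fb(a,b)+O(A/|m|).\]
In both cases, the sum over $\pm m$ is $O(A/|m|)$ by Lemma \ref{LEM:b}.
\end{proof}

\subsection{Nonlinear analysis via a normal form}\label{SUBSEC:NF}

\begin{proposition}\label{PROP:NF}
Let $K_0\ge100\jb\kk$. There are polynomials $B_n=B_n^{(3)}+B_n^{(5)}$ of frequency $n$, independent of $\be$, with $B_{-n}=\overline{B_n}$ and $B_n=0$ for $N\le K_0$, such that
\[\nn{B_n^{(3)}}\lesssim N^{-3\be+},\qquad\nn{B_n^{(5)}}\lesssim N^{-5\be+},\qquad\nn{R_n}\lesssim K_0^2N^{2-7\be+},\]
where $R_n=F_n+\D B_n+B_n'[F]-i\Theta_n(w+B)(w_n+B_n)$.
\end{proposition}

\begin{proof}
Call a polynomial of frequency $n$ \emph{negligible} if its norm is $\lesssim N^{2-7\be+}$. This covers the bounds $N^{1-5\be+}$ and $N^{-3\be+}$. Call $Y$ a \emph{corrector} if $\nn Y\lesssim N^{-5\be+}$ and $Y'[F]$ is negligible. Call $X$ \emph{removable} if $X-\D Y$ is negligible for some corrector $Y$. We write $\equiv$ for equality modulo removable terms.

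Given the bounds on $B$, \eqref{c} shows that $\Theta_n(w+B)(w_n+B_n)-\Theta_n(w)w_n$ is negligible. The case $N\le K_0$ then follows from \eqref{QF}. Fix $n>K_0$ and set
\begin{equation}\label{B3}
B^{(3)}_n=-6\sums_{a+b+c=n}\frac{a\,\fb(b,c)}{\Phi(a,b,c)}w_aw_bw_c.
\end{equation}
Then $F_n+\D B_n^{(3)}=i\Theta_n(w)w_n$. By \eqref{sum2} and \eqref{QF}, an unpaired cubic form $Y$ with frequency of size $N$ and symbol $O(A/|\Delta|)$ satisfies
\begin{equation}\label{cubic}
\nn Y\lesssim AN^{-1-3\be+},\qquad\nn{Y'[F]}\lesssim AN^{1-5\be+}.
\end{equation}
The symmetric symbol of $B_n^{(3)}$ is $-2\fs/\Phi$, so $A=N$ gives its bound. It remains to show that $(B_n^{(3)})'[F]$ is removable. We then take $-B_n^{(5)}$ to be the corrector.

Let $\chi(x)=\chi_0(x/N)$, where $\chi_0$ is smooth and even, vanishes on $|x|\le\frac1{20}$, and equals $1$ on $|x|\ge\frac1{10}$. Put
\[\mu=\int w^2,\qquad\sC=w^3-3\mu w,\qquad\widetilde E=E\circ\PP_{N/100}.\]
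Split $F=F^0+F^1+F^2+F^3$, where
\[F^0=2\dx\sC,\quad F^1=6\widetilde E\,\chi(D)w_x,\quad F^2=6\widetilde E\,(1-\chi(D))w_x,\quad F^3=6(E-\widetilde E)w_x.\]
Note that $\sC_k=\sum^*w_aw_bw_c-3|w_k|^2w_k$. Lemmata \ref{LEM:b} and \ref{LEM:wick} give, for $k\ne0$,
\begin{equation}\label{CF}
\nn{\sC_k}\lesssim|k|^{1-3\be},\qquad\nn{F_k^3}\lesssim(1+|k|/N)|k|^{1-3\be}.
\end{equation}
Define
\[Z=\frac{2n}3\sums_{a+b+c=n}\frac{w_aw_bw_c}\Delta,\qquad
U_k=-6\sums_{\substack{a+n_1+n_2=k\\|n_1|,|n_2|\le N/100}}\frac{a\chi(a)\fe(n_1,n_2)}{\Phi(a,n_1,n_2)}w_aw_{n_1}w_{n_2}.\]
Then $\D U_k=-F_k^1$. By \eqref{phase} and Lemma \ref{LEM:b}, $B_n^{(3)}-Z-U_n$ has symbol $O(1/|\Delta|)$, so \eqref{cubic} applies to it with $A=1$. Also, $Z'[F^3]$ is negligible by \eqref{sum2} and \eqref{CF}. Hence
\begin{equation}\label{four}
(B_n^{(3)})'[F]\equiv Z'[F^0]+Z'[F^1]+Z'[F^2]+U_n'[F].
\end{equation}

\medskip
\noi$\bullet$ {\bf Case 1:} the term $Z'[F^0]$.
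\quad With \eqref{param}, put
\[Z_d=\sum\iota(y_1)\cdots\iota(y_{d-1})\,w_{n_1}\cdots w_{n_d},\qquad d=3,5.\]
Symmetrization gives $Z_3-Z=w_n\sum_{|m|\ne N}|w_m|^2/(n^2-m^2)$. The derivative of this term along $F^0$ is $O(N^{1-5\be+})$, so we may replace $Z$ by $Z_3$.

\smallskip
\noi\emph{(a) $Z_5$ is a corrector.} The bound on $Z_5$ follows from \eqref{sum1}. Let $M$ and $L$ be the largest and the third largest of the $[n_j]$. By \eqref{sum1} and \eqref{QF}, the corresponding blocks contribute $M^{2-4\be+}L^{-\be}N^{-2\be}$ to $\nn{Z_5'[F]}$. We claim that there is a further factor $(L/M)^{\frac12}$. The sum over $M\ge L\ge N$ is then $O(N^{2-7\be+})$, since $\be>\frac25$.

To prove the claim, let $M\ge100L$, and let $i<j$ be the positions of the two large entries. Then $|y_l|\sim M$ for $i\le l<j$, and $|y_l|\lesssim L$ otherwise. If $j>i+1$, both arguments of the $(i+1)$-st kernel in the proof of \eqref{sum1} have size $M$. Its squared norm is therefore $O(M^{-1}M_{i+1}^{1-2\be})$, which gives the gain. If $j=i+1$, average the symbol over the exchange of $n_i$ and $n_{i+1}$. This exchange only replaces $y_i$ by $y_i^*=-2n-y_{i-1}-y_i-y_{i+1}$, and $\iota(y_i)+\iota(y_i^*)=O(L/M^2)$.

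\smallskip
\noi\emph{(b) The contribution of $\ell$.} A telescoping sum gives
\begin{equation}\label{tele}
\Phi(n_1,\dots,n_5)=\sum_{j=2}^4(-1)^{j-1}y_{j-1}y_j\big\{3(2n+y_{j-1}+y_j)+f(y_{j-1},y_j)\big\},
\end{equation}
where $f(y,y')=\iota(y)\iota(y')\{\ell(n+y+y')-\ell(n+y)-\ell(n+y')+\ell(n)\}$. For $yy'\ne0$, this is the mean of $\ell''(n+1+r+r')$. Here $\ell''$ is the second difference in \eqref{ell}, which is odd and bounded, $r$ is uniform on the integers of $[0,y)$ or $[y,0)$, and $r'$ is defined likewise from $y'$.

Fix $j$ and the two variables other than $y_{j-1},y_j$. The part of $\D Z_5$ containing $f(y_{j-1},y_j)$ involves a cubic form in $(n_{j-1},n_j,n_{j+1})$ with the bounded symbol $f$. Its frequency $k$ and the other two entries form a triple as in \eqref{param}. Let $A$ be the largest value of $[\,\cdot\,]$ on that triple.

Suppose that two of $n_{j-1},n_j,n_{j+1}$ equal $m$ and $-m$, with $|m|\gg A$. Each of $y_{j-1},y_j$ is then either $\pm m+O(A)$, or is $O(A)$ and independent of $m$. At least one is of the first kind. Replacing $m$ by $-m$ therefore reflects the law of $n+1+r+r'$, up to $O(A/|m|)$ in total variation. Since $\ell''$ is odd, the symmetrized symbol is $O(A/|m|)$. Lemma \ref{LEM:wick}\,(b) bounds the cubic form by $A^{1-2\be}\jb k^{-\be}$. By \eqref{sum1} with $d=3$, the total is $O(N^{1-5\be+})$.

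\smallskip
\noi\emph{(c) An identity.} Let $\D_0Z_5$ be $\D Z_5$ with $f$ omitted. By (a) and (b), $\D_0Z_5\equiv0$. In the $j$-th term of \eqref{tele}, sum over all $y_{j-1},y_j$ and subtract the terms where one of them vanishes. The terms $j=2,4$ are equal, and we obtain
\[\D_0Z_5=\sum_{y,y'}\iota(y)\iota(y')\big\{-6i\,\Sigma_1w_{-n-y-y'}+3i\,\Sigma_2w_{n+y}\big\}w_{n+y'}.\]
Here, with $k=n+y$ and $k'=-n-y-y'$,
\begin{align*}
\Sigma_1&=(n-\tfrac k3)(w^3)_k-n\mu w_k-(n-\tfrac y2)w_n(w^2)_y+2n|w_n|^2w_k,\\
\Sigma_2&=(n+\tfrac{k'}3)(w^3)_{k'}-(n-\tfrac{y'}2)w_{-n-y}(w^2)_{-y'}\\
&\qquad-(n-\tfrac y2)w_{-n-y'}(w^2)_{-y}+2nw_nw_{-n-y}w_{-n-y'}.
\end{align*}
Define
\begin{gather*}
\sa(v)=\sum_y\iota(y)w_{n+y}v_{-n-y},\qquad\mathsf V=\sum_y\iota(y)w_{n+y}(w^2)_{-y},\\
\mathsf S=\sum_{a+b+c+d=0}\iota(c+d)\iota(b-n)w_aw_bw_cw_d.
\end{gather*}
Now add $Z_3'[F^0]$, using $F^0_k=2ik(w^3)_k-6ik\mu w_k$. The terms with $\mu$ cancel. The coefficients of $(w^3)_k$ and $(w^3)_{k'}$ become $6iy$ and $-3i(y+y')$. After summation, two terms containing $w^4$ cancel, leaving $6i\{w_n\sa(w^3)-\sa(w)(w^3)_n\}$. The terms with $\frac y2$ and $\frac{y'}2$ give $-3i$ times the same bracket. The bracket is unchanged if $w^3$ is replaced by $\sC$. Thus
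\begin{align}
Z_3'[F^0]+\D_0Z_5&=3i\{w_n\sa(\sC)-\sa(w)\sC_n\}-12in|w_n|^2Z_3+6in\,\sa(w)^2w_n\notag\\
&\quad-6in\,\sa(w)\mathsf V+6in\,w_n\mathsf S.\label{identity}
\end{align}
By \eqref{CF}, $\nn{\sa(w)}\lesssim N^{-2\be+}$ and $\nn{\sa(\sC)}\lesssim N^{1-4\be+}$. So the terms on the right of the first line are $O(N^{1-5\be+})$.

\smallskip
\noi\emph{(d) The term $n\sa(w)\mathsf V$.} The paired part of $\mathsf V$ is $O(N^{-3\be+})$, so its contribution is negligible. The unpaired part of $n\mathsf V$ equals $\D Y$, with $Y$ as in \eqref{cubic} and $A=N$. After grouping $\pm m$, the coefficient of $|w_m|^2$, $m\geq1$, in $\sa(w)$ is $O(N\jb{m-N}^{-1}(m+N)^{-1})$. Hence $\nn{\sa(w)'[F]}\lesssim N^{2-4\be+}$. It follows that $\sa(w)Y$ is a corrector, and $\D(\sa(w)Y)=\sa(w)\D Y$.

\smallskip
\noi\emph{(e) The term $nw_n\mathsf S$.} Let $M=\max(|a|,|b|,|c|,|d|)$. On $M\le N/2$, write
\[\frac n{b-n}=-1-\frac bn-\frac{b^2}{n(n-b)}.\]
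The first term cancels under $(a,b)\leftrightarrow(c,d)$. After symmetrizing in $a,b$, the second contributes
\begin{equation}\label{L4}
\frac1{2n}\big\|\PP\big((\PP_{N/2}w)^2\big)\big\|_{L^2}^2
\end{equation}
to $n\mathsf S$. This is $O(N^{1-4\be})$ by Lemma \ref{LEM:wick}\,(a). The rest of $n\mathsf S$ has symbol
\[O\Big(|\iota(a+b)|\,\frac N{\jb{b-n}}\min\big(1,\tfrac MN\big)^2\Big).\]
Its terms with $M\le\kk$ are $O(N^{-2})$. Its paired terms are multiples of $|w_a|^2|w_b|^2$. They sum to $O(N^{1-4\be+})$, because
\[\sum_{a\ne0}\frac{|\iota(a+b)|}{|a|^{2\be}}\min\big(1,\tfrac MN\big)^2\lesssim N^{-2\be+},\qquad
\sum_{b\ne0}\frac{N|b|^{-2\be}}{\jb{b-n}}\lesssim N^{1-2\be+}.\]
Divide the remaining symbol by $i\Phi$, and call the result $Y$. For fixed $b$, apply \eqref{phase} and \eqref{sum2} to $(a,c,d)$, whose sum is $-b$. With $\vartheta=0$ for $Y$ and $\vartheta=2-2\be$ for $Y'[F]$, we get the bound
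\[\sum_{b\ne0}\frac{N|b|^{-2\be}}{\jb{b-n}}\sum_{M\text{ dyadic}}\min\big(1,\tfrac MN\big)^2M^{\vartheta-1-2\be+}\lesssim N^{\vartheta-4\be+}.\]
So $w_nY$ is a corrector. We conclude that $Z'[F^0]\equiv0$.

\medskip
In the remaining cases, $n_1,n_2$ denote the arguments of $\fe$. We write $p=n_1+n_2\ne0$ and $L=\max(|n_1|,|n_2|)\le N/100$. On each dyadic block,
\begin{equation}\label{low}
\sum_{L\sim L_0}|p|^{-1}|n_1n_2|^{-\be}\lesssim L_0^{1-2\be+}.
\end{equation}
With Lemma \ref{LEM:wick}\,(a), this gives the following rule.
\begin{itemize}
\item[($*$)] A quintic form in $(n_1,n_2,a,b,c)$ of frequency $n$, with symbol $O(\frac1{N|p|})$ and with $(a,b,c)$ unpaired, is negligible.
\end{itemize}
Put $\phi(a)=\chi(a)/a$ and $\xi_p=2\widetilde E_p/p$. By \eqref{phase}, the symbol of $U_k$ is
\begin{equation}\label{U}
\frac{2\fe(n_1,n_2)}p\,\phi(a)\big(1+O(L/|a|)\big).
\end{equation}
Since $|\fe|\lesssim1/L$, \eqref{low} and \eqref{QF} give
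\begin{equation}\label{xi}
\begin{gathered}
\sum_p\nn{\xi_p}\lesssim1,\qquad\sum_p\nn{\xi_p'[F]}\lesssim N^{2-4\be+},\\
\nn{U_k}\lesssim N^{-1}|k|^{-\be},\qquad\nn{U_k'[F]}\lesssim N^{-1}|k|^{2-3\be}.
\end{gathered}
\end{equation}
In the same way, the part of $U_n'[F]$ where the derivative falls on $w_{n_1}w_{n_2}$ is $O(N^{1-5\be+})$. So is the part coming from the error in \eqref{U}. Moreover, $F^2_{n-p}=0$, and $F^3_{n-p}$ contributes $O(N^{-3\be})$. Therefore
\[U_n'[F]\equiv I_0+I_1,\qquad I_j=\sum_p\xi_p\frac{F^j_{n-p}}{n-p}.\]

\medskip
\noi$\bullet$ {\bf Case 2:} the term $Z'[F^1]+I_0$.
\quad By \eqref{sum2} and \eqref{xi}, $Z'[U]$ is a corrector. Since $\D(Z'[U])=(\D Z)'[U]-Z'[F^1]$, we have $Z'[F^1]\equiv(\D Z)'[U]$. With $k=n-p$, \eqref{phase} and \eqref{U} show that $(\D Z)'[U]$ equals
\[-6i\sum_{n_1,n_2}\frac{2\fe(n_1,n_2)}pw_{n_1}w_{n_2}
\sum_{\substack{a+b+c=k\\a\ne k;\ b,c\ne n}}n\phi(a)\big(1+O(L/|a|)\big)w_aw_bw_c.\]

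We replace the inner range by the unpaired triples. This only affects terms with $b$ or $c$ in $\{n,k\}$. Say $c\in\{n,k\}$, so that $a+b\in\{-p,0\}$. Each such term is $O(N^{-3\be})$. As $\phi$ is odd, $|\phi(a)+\phi(b)|\lesssim L(N+|a|)^{-2}$. Symmetrizing in $a,b$ therefore bounds their sum by $LN^{-3\be}$. By \eqref{low}, the change is negligible.

By ($*$), we may next replace the inner symbol by $k\phi(a)$. Also $F^0_k/k=2i\sC_k$ and $k\phi(k)=1$. Hence
\[Z'[F^1]+I_0\equiv2i\sum_p\xi_p\sums_{a+b+c=k}\tau\,w_aw_bw_c,\qquad\tau=k\{\phi(k)-\phi(a)-\phi(b)-\phi(c)\}.\]
Since $\phi$ is odd, the last bracket is half of the third central difference of $\phi$ at $0$, with steps $a+b$, $b+c$, $c+a$. Thus $|\tau|\lesssim\min(1,|\Delta|/N^3)$. By \eqref{cubic} and \eqref{xi},
\[Y=2\sum_p\xi_p\sums_{a+b+c=k}\frac\tau{\Phi(a,b,c)}w_aw_bw_c\]
is a corrector. The full phase is $\Phi(a,b,c)+\Phi(k,n_1,n_2)$, and the second summand is $O(|p|N^2)$. It contributes a symbol $O(|\fe|/N)$ to $\D Y$, which is covered by ($*$). So $Z'[F^1]+I_0\equiv0$.

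\medskip
\noi$\bullet$ {\bf Case 3:} the term $I_1$.
\quad Let $p',L'$ refer to the pair inside $F^1$. By ($*$) and symmetry,
\[I_1\equiv3i\sum_{p,p'}p'\xi_p\xi_{p'}w_{n-p-p'}=\frac{3i}2\sum_{p,p'}(p+p')\xi_p\xi_{p'}w_{n-p-p'}.\]
By \eqref{xi}, $Y=-\frac1{2n^2}\sum\xi_p\xi_{p'}w_{n-p-p'}$ is a corrector. Its phase is
\[-3(p+p')n^2+O\big((|p|+|p'|)(L+L')N\big).\]
The error contributes a symbol $O(\frac1{N|p|}+\frac1{N|p'|})$ to $\D Y$. Applying ($*$) to either pair, we get $I_1\equiv0$.

\medskip
\noi$\bullet$ {\bf Case 4:} the term $Z'[F^2]$.
\quad The function $\zeta(a)=a(1-\chi(a))$ is odd, uniformly Lipschitz, and supported in $|a|\le N/10$. The term has the symbol
\[\frac{12in\,\fe(n_1,n_2)\,\zeta(a)}{(k+b)(b+c)(c+k)},\qquad k=a+p\ne0,\quad k+b+c=n,\]
on the set where the denominator is nonzero. If $|b|,|c|>N/5$, the denominator is $\gtrsim N^3$ and ($*$) applies.

Otherwise, say $|b|\le N/5$. Put $r=a+b+p\ne0$, so that the denominator is $r(n-a-p)(n-b)$. We have $\zeta(a)\mathbf 1_{a+p\ne0}=\zeta(a)+O(|p|)$ and $|\zeta(a)+\zeta(b)|\lesssim|r|+|p|$. After symmetrizing in $a,b$, the symbol is therefore
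\[O\Big(\frac{|r|+|p|}{NL|r|}\Big).\]
If $|r|>|p|$, then $a+b\ne0$ and ($*$) applies. If $|r|\le|p|$, the symbol is $O(\frac1{N|r|})$. In that case, fix $b,c$ and apply Lemma \ref{LEM:wick}\,(b) to $(n_1,n_2,a)$ with $A=N$. This gives the bound
\[\sum_{0<|r|,|b|\le N}\frac{N^{-\be}|b|^{-\be}}{N|r|}\,N^{1-2\be}\jb{r-b}^{-\be}\lesssim N^{1-5\be+}.\]

Cases 1--4 show that the right-hand side of \eqref{four} is removable.
\end{proof}

\subsection{Local well-posedness}\label{SUBSEC:LWP}

From now on,
\[\be=1+\al\in(\tfrac7{16},1],\qquad\rho=\min(\be,\tfrac12),\qquad\gamma=8\rho-3=\min(1,8\al+5)>\tfrac12.\]
Let $H$ be the mean-zero subspace of $H^\be(\T)$, with norm $\|\cdot\|$. Put $\psi_0=-\frac16\dx^{-1}u_0$. For $J\in\mathbb N\cup\{\infty\}$, define
\[\psi_n^J(t)=e^{it(\ld(n)+\Theta_n(\PP_J\psi_0))}(\PP_J\psi_0)_n,\qquad\psi=\psi^\infty.\]
The phases depend only on the moduli $|g_m|$. Hence $\psi^J(t)$ has the same law as $\PP_J\psi_0$. Comparing with \eqref{theta}, we have $\Theta_n(\psi_0)=\theta_n$ for large $N$. So $\Psi$ and $-6\dx\psi$ differ in finitely many modes.

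For a polynomial $X$ and a fixed $T_0\ge1$, put
\[X^*=\sum_{K=1,2,4,\dots}\ \sup_{J,\ |t|\le T_0,\ \|h\|\le2}\big|(X\circ\PP_K-X\circ\PP_{K/2})(\psi^J(t)+h)\big|.\]

\begin{lemma}\label{LEM:unif}
Let $\be'<\be$. For $p\ge p_0(\be,\be')$, we have
\[\|X^*\|_{L^p(\Omega)}\le Cp^C\jb\kk^{C/p}\nn X_{\be'}.\]
\end{lemma}

\begin{proof}
Let $Y=X\circ\PP_K-X\circ\PP_{K/2}$. By \eqref{tail}, $\nn Y_\be\le CK^{\be'-\be}\nn X_{\be'}$.

First fix $J$ and $t$. Write $Y(\psi^J(t)+h)=\sum_jY_j(h)$, with $Y_j$ homogeneous of degree $j$. Let $\psi'$ be an independent copy of $\sum_{0<|n|\le K}|n|^{-\be}g_ne^{inx}$. Up to a constant factor, it is a standard Gaussian vector in $\PP_KH$. The supremum of $|Y_j|$ on the unit ball is at most the Hilbert-Schmidt norm of its symmetric tensor. By projection onto the $j$-th Wiener chaos, that norm is at most $C\|Y_j(\psi')\|_{L^2(\psi')}$.

Now $Y_j(\psi')$ is the coefficient of $r^j$ in $Y(\psi^J(t)+r\psi')$. For $|r|\le\frac12$, the latter has $L^2$ norm at most $\nn Y_\be$. Polynomial interpolation and hypercontractivity give
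\begin{equation}\label{ball}
\Big\|\sup_{\|h\|\le3}|Y(\psi^J(t)+h)|\Big\|_{L^{2p}}\le Cp^C\nn Y_\be.
\end{equation}

Next, let $\Gamma=1+\sup_nN^{-\frac1{16}}|g_n|$. By \eqref{c}, $|\Theta_n(\PP_J\psi_0)|\lesssim\Gamma^2N$. For $J\ge N$, also $|\Theta_n(\PP_J\psi_0)-\Theta_n(\psi_0)|\lesssim\Gamma^2NJ^{-\frac34}$. So, on $\{2^j\le\Gamma<2^{j+1}\}$, every $\PP_K\psi^J(t)$ is within distance $1$ in $H$ of some $\PP_K\psi^{J'}(t')$, where $(J',t')$ ranges over a deterministic set of at most $C(2^j\jb\kk K)^C$ points. This event has probability at most $Ce^{-c4^j}$.

Apply \eqref{ball} at these points, use H\"older's inequality, and sum in $j$. The $K$-th term of $X^*$ then has $L^p$ norm at most $Cp^C(\jb\kk K)^{C/p}\nn Y_\be$. This is summable in $K$ for large $p$.
\end{proof}

When $X^*<\infty$, the telescoping series defines $X(\psi^J(t)+h)$, also for $J=\infty$. It is a polynomial in $h$, continuous in $t$, and bounded by $X^*$. It converges as $J\to\infty$, uniformly in $(t,h)$. By Markov's inequality, the same statements hold, up to a constant, for its first two derivatives in $h$ on the unit ball.

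\medskip
\noi{\bf The event $\Omega_T$.} Fix $\eps>0$ with $\gamma-3\eps>\frac12$, and put
\[s_1=\be+6\rho-2-\eps,\qquad s_2=\be+\gamma-3\eps.\]
Then $\be+\frac12<s_2<s_1$, so $\|v\|\le C|v|_{s_2}$. Let $\eta=\eps/40$. Apply \eqref{QF}, Lemma \ref{LEM:G} and Proposition \ref{PROP:NF} with the exponent $\rho-2\eta$, and then Lemma \ref{LEM:norm}. We obtain
\[\nn{X_n}_{\be-2\eta}\le A_XN^{-s_1-\eps/2},\qquad X\in\{Q,B,\NN,R\},\]
with $A_Q=C$, $A_B=A_\NN=\kk^C$ and $A_R=\kk^CK_0^2$. Since $Q\circ\PP_{\kk/2}=0$, \eqref{tail} gains a factor $\kk^{-\eta}$ in $\nn{Q_n}_{\be-\eta}$. Take $K_0$ to be a large power of $\kk$, so that $A_BK_0^{-\eps/4}\le\kk^{-\eta}$.

Now apply Lemma \ref{LEM:unif} with $p=\kk^{\dl_0}$ for a small $\dl_0>0$. Sum the $p$-th powers in $n$ and use Chebyshev's inequality. Outside an event of probability at most $Ce^{-\kk^{\dl_0}}$, we have for all $n$
\begin{equation}\label{good}
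Q_n^*+B_n^*\le\kk^{-\eta/2}N^{-s_1},\qquad\NN_n^*+R_n^*\le\kk^CN^{-s_1},\qquad|g_n|\le\kk N^\eps.
\end{equation}
Given a small $T$, define $\kk$ by $T=\kk^{-C_1}$, with $C_1$ large. Let $\Omega_T$ be the event \eqref{good}. We freely remove null sets from it.

\medskip
\noi{\bf Uniform bounds.} For finite $J$, put $x=-\frac16\dx^{-1}u^J-\psi^J$, so that $x(0)=0$. Consider a subinterval of $[-T,T]$, containing $0$, on which $\|x\|\le\frac12$. By \eqref{good} and the contraction principle, there is a unique $h$ in the unit ball of $H$ with
\begin{equation}\label{xh}
h+Q(\psi^J+h)=x.
\end{equation}
It is $C^1$ in time, and $w=\psi^J+h$ satisfies \eqref{miura}. The map $\dx^{-1}\mathcal B$ is bounded from $H^s\times H^s$ to $H^{s+\frac14}$ for $s\ge0$. Hence $w$ and $w_t$ are smooth, and Lemma \ref{LEM:G} applies.

Put $z=w+B(w)$ and $y=z-\psi^J$. By \eqref{chain},
\begin{equation}\label{zeq}
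\begin{gathered}
\dt z_n=i(\ld(n)+\Theta_n(z))z_n+f_n,\qquad y=h+B(\psi^J+h),\\
f=R(w)+(I+B'(w))(I+Q'(w))^{-1}\NN(w).
\end{gathered}
\end{equation}
The inverse is a Neumann series. By \eqref{good}, the map $h\mapsto f$ is bounded and Lipschitz from the unit ball of $H$ to the norm $|\cdot|_{s_1}$, with constants $\kk^C$. Also $y(0)=(B-Q)(w(0))$, so $|y(0)|_{s_1}\le\kk^{-\eta/2}$.

Since $\Theta_n$ is real, $|z_n|$ changes at rate at most $|f_n|$. Hence $\big||z_n|-|\psi_n^J|\big|\le N^{-s_1}$ when $C_1$ is large. As $\be-\eps+s_1\ge1+\gamma-2\eps$, \eqref{c} gives
\begin{equation}\label{shear}
|\Theta_n(z)-\Theta_n(\psi^J)|\lesssim\sum_m|c(n,m)|m^{-\be+\eps-s_1}\lesssim N^{-\gamma+2\eps}.
\end{equation}
The equation for $y$ is
\begin{equation}\label{yeq}
\dt y_n=i(\ld(n)+\Theta_n(z))y_n+i\big(\Theta_n(z)-\Theta_n(\psi^J)\big)\psi^J_n+f_n.
\end{equation}
Therefore $|y(t)|_{s_2}\le\kk^{-\eta/2}+\kk^CT$. For large $C_1$, the quantities $|y|_{s_2}$, $|h|_{s_2}$ and $|x|_{s_2}$ are all at most $4\kk^{-\eta/2}$. In particular, $\|x\|\le\frac14$. By continuity, these bounds hold on all of $[-T,T]$, uniformly in $J$.

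\medskip
\noi{\bf Convergence and uniqueness.} For each $n$, the functions $y_n^J$ are uniformly Lipschitz in $t$. With the bound on $|y^J|_{s_2}$, this makes $\{y^J\}$ precompact in $C([-T,T];H)$. Along a convergent subsequence, $h^J$ converges too, because $h\mapsto B(\psi^J+h)$ is a contraction. The limit solves \eqref{zeq} with $J=\infty$, and satisfies $\|h\|\le1$ and $h(0)+Q(\psi_0+h(0))=0$.

Let $z,\tilde z$ be two such solutions. They agree at $t=0$, and they obey the bounds above. For $t\ge0$, put $d(t)=\sup_{[0,t]}\|z-\tilde z\|$. Then $\|h-\tilde h\|\le2d$ and $|f-\tilde f|_{s_1}\lesssim d$. Hence
\[\big|\dt(|z_m|^2-|\tilde z_m|^2)\big|\le2|z_m||f_m-\tilde f_m|+2|z_m-\tilde z_m||\tilde f_m|\lesssim d\,|m|^{-\be+\eps-s_1}.\]
As in \eqref{shear}, $|\Theta_n(z)-\Theta_n(\tilde z)|\lesssim d\,N^{-\gamma+2\eps}$. So $|z_n-\tilde z_n|$ changes at rate $\lesssim d\,N^{-s_2}$. This gives $d(t)\lesssim\int_0^td$, and $d=0$. Negative times are treated in the same way.

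Thus the whole sequence $h^J$ converges. By \eqref{xh}, $x^J$ converges to some $x$ in $C([-T,T];H)$. By dominated convergence, $\psi^J\to\psi$ in $C([-T,T];H^s)$ for $s<\be-\frac12$. This proves Theorem \ref{THM:1}\,(i), with $u=-6\dx(\psi+x)$.

Finally, keep $\kk$ and $K_0$ fixed and decrease $\eps$. By Lemma \ref{LEM:unif}, \eqref{good} still holds with almost surely finite constants. Since $\|h\|\le1$ is already known and $G=\NN-Q'[G]$, the estimates \eqref{shear}--\eqref{yeq} can be repeated. They give
\begin{equation}\label{reg}
|x_n|+|y_n|+|h_n|+|f_n|+|G_n|\lesssim_\omega N^{-\be-\gamma+}\quad\text{on }[-T,T].
\end{equation}
This proves the first assertion of Theorem \ref{THM:1}\,(iii).

\section{On optimality and long times}\label{SEC:5}

In this section, implicit constants may depend on $\omega$. To show that $v\notin C([-T,T];H^\s)$, it suffices to show that $\sup_t\|(\PP_{2K}-\PP_K)v(t)\|_{H^\s}$ does not tend to $0$.

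\subsection{The phase correction}\label{SUBSEC:phase}

Let $\s_*=\al-\frac12+\max(1+2\al,0)$. The coefficients of $\Psi-S(t)u_0$ have modulus $|e^{it\theta_n}-1||\widehat u_0(n)|$. By \eqref{c}, $|\theta_n|\lesssim N^{1-2\be+}=N^{-1-2\al+}$. So $\Psi-S(t)u_0\in C(\R;H^\s)$ for $\s<\s_*$. With \eqref{reg}, this proves the sufficiency in (ii).

Suppose $\al<0$, so that $\be<1$. By \eqref{c}, the sum $\sum_{m\ne N}c(n,m)|\psi_{0,m}|^2$ has variance $O(N^{-2}+N^{1-4\be+})$. Let $e_n$ be its mean. Hypercontractivity and the Borel-Cantelli lemma give, for some $\dl>0$,
\[\theta_n=c(n,N)|\psi_{0,n}|^2+e_n+O(N^{1-2\be-\dl}).\]
For large $n>0$ we have $|c(n,n)|\sim n$. Consider the independent events
\[|g_n|\ge1,\qquad\big|c(n,n)|\psi_{0,n}|^2+e_n\big|\ge n^{1-2\be}.\]
The second condition excludes only an interval of bounded length for $|g_n|^2$, so the probabilities are bounded below. Almost surely, these events occur for a fixed positive proportion of $n\in(K,2K]$, for all large $K$.

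The average of $|e^{it\theta}-1|^2$ over $[0,T]$ is $\gtrsim_T\min(1,\theta^2)$. Therefore
\[\sup_{0\le t\le T}\|(\PP_{2K}-\PP_K)(\Psi-S(t)u_0)\|_{H^{\s_*}}^2\gtrsim K^{2\s_*+1-2\al}\min(1,K^{-2-4\al})=1.\]
On the other hand, $u-\Psi\in C([-T,T];H^{\s_*})$, since $\gamma>\max(1+2\al,0)$. This proves (ii) for $\al<0$.

\subsection{The gain of one derivative is sharp}

Let $\be>\frac12$, so that $\gamma=1$. Let $K$ be dyadic and large, $n\in(K,2K]$, and $L=K^\eta$ with $\eta>0$ small. Put $A=\PP_Lw+Q(\PP_Lw)$. We claim that
\begin{equation}\label{lead}
Q_n-B_n=\frac2{in}\sum_{0<|p|\le2L}A_pw_{n-p}+X_n,\qquad X_n^*\lesssim K^{-\be-1-\dl},
\end{equation}
almost surely, for some $\dl>0$.

Let $\frac12<\be'<\be$. The terms of $Q_n$ and $B_n^{(3)}$ with two indices larger than $L$ have $\nn\cdot_{\be'}$ norm $O(K^{-\be'-1+}L^{\frac12-\be'})$. This follows from orthogonality for $Q_n$, and from \eqref{sum2} with an exponent close to $\frac12$ for $B_n^{(3)}$. In the other terms, use $\fb(p,n-p)=1+O(K^{-1})$ for $Q_n$. For $B_n^{(3)}$, use the following consequence of \eqref{phase}, valid for $|b|,|c|\le L$ and $p=b+c\ne0$:
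\[-\frac{6\,\fs(n-p,b,c)}{\Phi(n-p,b,c)}=\frac{2\fb(b,c)}{np}+O(LK^{-2}).\]
Also $\nn{B_n^{(5)}}_{\be'}\lesssim K^{-\be'-2+}$. Taking $\be'$ close to $\be$ and applying Lemma \ref{LEM:unif} gives \eqref{lead}.

Let $0\le t\le K^{-1}$ and $k\sim K$. The frequencies $\Theta_k$ are bounded, so \eqref{yeq} and \eqref{reg} give
\[y_n(t)=e^{it\ld(n)}y_n(0)+O(K^{-\be-2+}),\qquad w_k(t)=e^{it\ld(k)}\psi_{0,k}+O(K^{-\be-1+}).\]
By \eqref{weq} and Lemma \ref{LEM:unif} applied to $F_m$, each $w_m$ is Lipschitz in time with constant $O(|m|^3)$. This holds uniformly in $J$, hence also in the limit. So $A_p(t)=A_p(0)+O(L^CK^{-1})$. Finally, $|\ld(n-p)-\ld(n-1)|\gtrsim K^2$ for $p\ne1$, $|p|\le2L$. Since $x_n=y_n+Q_n-B_n$, we obtain, for small $\eta$ and $\dl$,
\[K\int_0^{1/K}e^{-it\ld(n-1)}x_n(t)\,dt=\frac2{in}A_1(0)\,\psi_{0,n-1}+O(K^{-\be-1-\dl}).\]

We have $w(0)\in L^2$ and $w(0)+Q(w(0))=\psi_0$. So $A_1(0)\to\psi_{0,1}\ne0$ as $K\to\infty$. The Cauchy-Schwarz inequality and the law of large numbers now give
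\[\sup_{0\le t\le1/K}\ \sum_{K<n\le2K}|x_n(t)|^2\gtrsim K^{-1-2\be}.\]
Thus $u-\Psi\notin C([-T,T];H^{\al+\frac12})$, which completes (iii).

If $\al=0$, then $\psi_n(t)-e^{it\ld(n)}\psi_{0,n}=O(K^{-3+})$ for $0\le t\le K^{-1}$. So the same lower bound applies to $u-S(t)u_0$. This completes (ii), and the proof of Theorem \ref{THM:1}.

\subsection{Smoothing for all times}

We prove Theorem \ref{THM:2}. We use three known results on mean-zero functions.
\begin{itemize}
\item[(A)] For every $T>0$, the KdV solution map extends continuously from $H^{-1}$ to $C([-T,T];H^{-1})$ \cite{KT}.
\item[(B)] If $-\frac12<s\le0$ and $|u(0)|_s<\infty$, then $\sup_{t\in\R}|u(t)|_s<\infty$ \cite[Theorem 1.1]{KM}.
\item[(C)] The map $w\mapsto w_x+\PP(w^2)$ is a real analytic diffeomorphism from $H^k$ onto $H^{k-1}$ for each integer $k\ge0$ \cite{KT2}.
\end{itemize}

Since $\ell=0$, we may take $\kk=0$ and $K_0=100$. Then $E=\NN=0$ and $\Theta_n(w)=-6n|w_n|^2$. Fix $T=T_0\ge1$ and a small $\eps>0$, and put
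\[\be_1=\be-2\eps>\tfrac12,\qquad s=\be+1-9\eps,\qquad v^J=-\tfrac16\dx^{-1}u^J,\qquad v=-\tfrac16\dx^{-1}u.\]
By (C), $v^J=w+Q(w)$ for a smooth $w$, which solves \eqref{weq} with $G=0$. By (A) and (C), $w$ is bounded in $L^2$, so $|Q(w)|_1\lesssim1$. Here and below, constants are uniform in $J$ and $|t|\le T$. Define $h,z,y$ as before, so that \eqref{yeq} holds with $f=R(w)$.

By (B), $C_0=1+\sup_t|v(t)|_{\be_1}$ is finite. We work on an interval containing $0$ on which $|v^J|_{\be_1}\le2C_0$. There, $|w|_{\be_1}+|h|_{\be_1}\lesssim1$.

We first note that, pathwise,
\begin{equation}\label{path}
|B(w)|_s\lesssim1,\qquad|R(w)|_s\lesssim1+|\PP(w^3)|_{\be_1}.
\end{equation}
Indeed, only Case 1 of Subsection \ref{SUBSEC:NF} is present, and its step (b) is empty. Apart from \eqref{L4}, all remaining terms were estimated by the triangle inequality from the bounds on $w_k$ and $\sC_k$, and each contains at most one factor $\sC_k$. Use those estimates with the exponent $\frac12-\eps$. Each term has a factor of frequency $\gtrsim N$, which supplies the extra decay $N^{\frac12-\eps-\be_1}$. The term \eqref{L4} is bounded by
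\[CN^{-1}\int w^4\le CN^{-1}\|w\|_{L^2}\|\PP(w^3)\|_{L^2}.\]
This proves \eqref{path}.

Next, we show that the bound on $R$ is linear in $|h|_s$. Lemmata \ref{LEM:norm}, \ref{LEM:wick} and \ref{LEM:unif} give $|(\psi^J)^j|_{\be_1}\lesssim1$ for $j=1,2,3$. Splitting the convolution according to the larger frequency gives $|v_1v_2|_{\be_1}\lesssim|v_1|_{\be_1}\|v_2\|_{H^{\be_1}}$. Moreover,
\[\|h^2\|_{H^{\be_1}}\lesssim|h|_{1+\eps}\,|h|_{\be_1+\frac12+\eps}\lesssim1+|h|_s.\]
The last step interpolates between $|h|_{\be_1}$ and $|h|_s$, and uses $s\ge\frac32+2\eps$. Writing $w^3=(\psi^J)^3+3(\psi^J)^2h+(3\psi^J+h)h^2$, and similarly for $w^2$, we get
\begin{equation}\label{lin}
|w^2|_{\be_1}+|w^3|_{\be_1}\lesssim1+|h|_s\lesssim1+|y|_s.
\end{equation}

At $t=0$ we have $h=-Q(w)$, so $|h|_1\lesssim1$. Hence $|w^2-(\psi^J)^2|_{\be_1-\eps}\lesssim1$ at $t=0$. It follows that $|h(0)|_s+|y(0)|_s\lesssim1$. Also,
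\[|\Theta_n(z)-\Theta_n(\psi^J)||\psi_n^J|\lesssim N^{1-2\be_1}|y_n|\le|y_n|.\]
By \eqref{yeq}, \eqref{path}, \eqref{lin} and Gronwall's inequality, $|y|_s\lesssim1$. By \eqref{lin} again,
\begin{equation}\label{final}
|v^J-\psi^J|_s=|h+Q(w)|_s\lesssim1.
\end{equation}

It remains to close the bootstrap. By \eqref{final}, $|v^J_n|\lesssim N^{-\be+\eps}$. So $N^{\be_1}|v_n^J|\le1$ for $N>K$, with $K$ independent of $J$. For $N\le K$ and large $J$, (A) gives $N^{\be_1}|v_n^J|\le C_0$. Thus $|v^J|_{\be_1}\le C_0$, and \eqref{final} holds on all of $[-T,T]$ for large $J$.

Letting $J\to\infty$ and then $\eps\to0$ proves the regularity in (iii). Subsection \ref{SUBSEC:phase} then gives the regularity in (ii). The necessity statements follow from Theorem \ref{THM:1}, since almost every $\omega$ lies in $\Omega_{1/j}$ for all large $j$. This proves Theorem \ref{THM:2}.

\end{document}
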